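\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kk}{\mathbf k}
\newcommand{\bC}{\mathbf C}
\newcommand{\dist}[1]{\|#1\|_{\T}}

\title[Discrete spherical averages in four dimensions]
{The endpoint estimate for discrete spherical averages in four dimensions}
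\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the normalized discrete spherical averages $A_\lambda$ on $\Z^4$
whose squared radius $\lambda$ is not divisible by $4$. We prove that
$A_\star f:=\sup_{4\nmid\lambda}|A_\lambda f|$ satisfies
\[
 \#\{x:A_\star f(x)>\alpha\}\le C\alpha^{-2}\sum_x|f(x)|^2 .
\]
Consequently $A_\star$ is bounded on $\ell^p(\Z^4)$ if and only if $p>2$.
This extends the theorem of Magyar, Stein and Wainger to dimension four
and proves a conjecture of Hughes.

More precisely, the maximal function obeys a strong $\ell^2$ estimate
once the largest single term is subtracted from each average. We deduce
that the maximal operator over any set $\Lambda$ of such squared radii is
bounded on $\ell^2$ exactly when
$\sum_{\lambda\in\Lambda}s_\lambda^{-1}<\infty$, where $s_\lambda$ counts
the representations of $\lambda$ by four squares. We also obtain the
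pointwise ergodic theorem in $L^2$ for totally ergodic actions of $\Z^4$.
\end{abstract}
\maketitle

\section{Introduction and main results}
For $\lambda\in\N$ and $f:\Z^4\to\mathbb C$, consider the average
\[
 A_\lambda f(x):=\frac1{s_\lambda}
 \sum_{\substack{n\in\Z^4\\|n|^2=\lambda}}f(x-n),
 \qquad s_\lambda:=\#\{n\in\Z^4:|n|^2=\lambda\}.
\]
Since $s_{4^j}=24$ for all $j\ge1$, the supremum of these averages over
all $\lambda$ is unbounded on every $\ell^p$ with $p<\infty$. The natural
set of squared radii is $\Lambda_0:=\{\lambda\in\N:4\nmid\lambda\}$, on
which Jacobi's formula reads
\begin{equation}\label{eq:jacobi}
 s_\lambda=8\sum_{t\mid\lambda}t\ge8\lambda .
\end{equation}
For $\Lambda\subset\Lambda_0$, put
\[
 M_\Lambda f:=\sup_{\lambda\in\Lambda}|A_\lambda f|
 \quad\text{and}\quad A_\star:=M_{\Lambda_0}.
\]

\subsection{The endpoint at \texorpdfstring{$p=2$}{p=2}}
In dimensions $d\ge5$, Magyar, Stein and Wainger \cite{MSW}, building on
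\cite{Mag97}, proved that the full discrete spherical maximal operator
is bounded on $\ell^p(\Z^d)$ exactly for $p>d/(d-2)$. Ionescu \cite{Ion}
obtained restricted weak type at the endpoint. Lacunary radii were
treated by Kesler, Lacey and Mena \cite{KLM}, and Lee, Li, Liang and Shen
\cite{LLLS} characterized endpoint estimates for factorial sequences and
blocks. These arguments sum the major arcs against the series
$\sum_qq^{1-d/2}$, which diverges for $d=4$.

Hughes conjectured that in dimension four $A_\star$ is bounded on
$\ell^p$ for every $p>2$; see \cite{HugT} and \cite[Section~1]{Hug}. He
proved an $\ell^2(\Z^4)$ bound for certain very sparse sequences
\cite{Hug}, and Anderson and Madrid \cite{AM} treated lacunary sequences.
For a single radius, sharp improving estimates in dimensions $d\ge4$ are
due to Han and Yang \cite{HY}. The boundedness of the supremum over all
odd $\lambda$ is described in \cite[Section~1.4]{HNW} as one of the major
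open problems of the field.

Our first result proves the conjecture together with its endpoint.

\begin{theorem}\label{thm:weak}
There is an absolute constant $C$ such that, for every $\alpha>0$ and
every $f\in\ell^2(\Z^4)$,
\[
 \#\{x\in\Z^4:A_\star f(x)>\alpha\}\le C\alpha^{-2}\|f\|_{\ell^2}^2 .
\]
The operator $A_\star$ is bounded on $\ell^p(\Z^4)$ if and only if
$2<p\le\infty$.
\end{theorem}

The strong $\ell^2$ estimate fails for a point mass. Our second result
says that this is \emph{the only obstruction}. Let
\[
 O_\lambda f(x):=\frac1{s_\lambda}\max_{|n|^2=\lambda}|f(x-n)|
\]
be the size of the largest single term in $A_\lambda f(x)$, and write
$t_+=\max\{t,0\}$.

\begin{theorem}\label{thm:onepoint}
There is an absolute constant $C$ such that, for every
$f\in\ell^2(\Z^4)$,
\[
 \Big\|\sup_{\lambda\in\Lambda_0}
 \big(|A_\lambda f|-O_\lambda f\big)_+\Big\|_{\ell^2}\le C\|f\|_{\ell^2}.
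\]
\end{theorem}

\subsection{Arbitrary sets of radii and pointwise convergence}
Theorem~\ref{thm:onepoint} determines the endpoint norm for every set of
radii up to an additive constant.

\begin{corollary}\label{cor:sets}
For every $\Lambda\subset\Lambda_0$,
\[
 \Big(\sum_{\lambda\in\Lambda}\frac1{s_\lambda}\Big)^{1/2}
 \le\|M_\Lambda\|_{\ell^2\to\ell^2}
 \le\Big(\sum_{\lambda\in\Lambda}\frac1{s_\lambda}\Big)^{1/2}+C .
\]
\end{corollary}

For example, $M_\Lambda$ is bounded on $\ell^2$ when $\Lambda$ consists of
the odd squares, and unbounded when $\Lambda$ consists of the primes. We
also obtain the four-dimensional case of Magyar's ergodic theorem for
spheres \cite{Mag02}, at the endpoint exponent.

\begin{corollary}\label{cor:ergodic}
Let $(\tau^n)_{n\in\Z^4}$ be a measure preserving action on a probability
space $(X,\mu)$ such that $q\Z^4$ acts ergodically for every $q\in\N$. If
$f\in L^2(\mu)$, then, for almost every $x\in X$,
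\[
 \lim_{\substack{\lambda\to\infty\\ \lambda\in\Lambda_0}}
 \frac1{s_\lambda}\sum_{|n|^2=\lambda}f(\tau^nx)=\int_Xf\,d\mu .
\]
\end{corollary}

\subsection{Outline of the proof}
The difficulty lies on the minor arcs at a single scale
$\lambda\simeq R^2$. For one radius, the Kloosterman refinement saves a
power of $R$. For the supremum, the point mass shows that no saving is
possible. We therefore replace the supremum by an arbitrary function
$\lambda(x)$ and determine the functions for which the saving fails.

We use Jutila's circle method \cite{Jut} with moduli $q=pr$ slightly
larger than $R$, where $p$ is a small prime and $r$ is a large prime. The
idea of choosing factorable moduli in this method is due to Munshi
\cite{Mun}. After Cauchy--Schwarz in the numerator modulo $r$, two
centers $x,x'$ interact only if
\begin{equation}\label{eq:collision}
 (x,\lambda(x))\equiv(x',\lambda(x'))\pmod r .
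\end{equation}
If such pairs are rare, or if their differences lie in a rational
hyperplane of small height, then the numerator modulo $p$ gives a power
saving.

Otherwise we prove that $\lambda$ agrees with a quadratic polynomial on
a large set. This \emph{inverse theorem} begins with an auxiliary
polynomial argument of the kind used by Walsh \cite{Wal} for the inverse
sieve problem. For quadratic $\lambda$ we again obtain a power saving,
except for the single term at $y_0$ when $\lambda(x)=|x-y_0|^2$. These
terms produce $O_\lambda f$. The quadratic case is related to Green's work
\cite{Gre} on generic quadratic forms in eight prime variables, which
uses the Weil representation. We need degenerate forms as well and argue
differently.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the results that we
quote. Section~\ref{sec:moduli} develops the decomposition with
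factorable moduli. Quadratic choices of the radius are treated in
Section~\ref{sec:quadratic}, and the general case is reduced to them in
Section~\ref{sec:inverse}. Section~\ref{sec:proofs} estimates the major
arcs and proves the results stated above.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $e(t)=e^{2\pi it}$, $e_q(t)=e(t/q)$ and $\Z_q=\Z/q\Z$. Fourier
transforms on $\Z^4$ and $\R^4$ are denoted by $\wh f$ and $\wt f$, and
$d\sigma_\lambda$ is the probability surface measure on the sphere of
radius $\lambda^{1/2}$. The symbol $\E$ denotes an average over a finite
set, and $\dist\xi$ is the distance from $\xi$ to the integer lattice in
the maximum norm. Unless it is a Lebesgue exponent, $p$ is a prime. The
Ramanujan sums and the normalized Gauss sums are
\[
 c_q(k)=\sum_{a\in\Z_q^\times}e_q(ak)\quad\text{and}\quad
 G(a,\ell,q)=q^{-4}\sum_{n\in\Z_q^4}e_q(a|n|^2+n\cdot\ell).
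\]
They satisfy $|c_q(k)|\le\gcd(q,k)$ and, for $a\in\Z_q^\times$,
$|G(a,\ell,q)|\le4q^{-2}$.

Throughout, $R$ is a large power of two and $\kappa=1/100$. Each of the
parameters $D,H,M,P$ has the form $R^\delta$ with a fixed exponent
$0<\delta\le\kappa$. Implicit constants, and the required size of $R$,
may depend on these exponents, on $\eps$ and on fixed cutoff functions.
They never depend on the function $\lambda(x)$. All exponents are
eventually absolute, and we do not optimize them.

Define
\[
 \mathfrak M=\{\xi\in\T^4:\dist{q\xi}\le R^{\kappa-1}
 \text{ for some }1\le q\le R^\kappa\},\qquad
 \mm=\T^4\setminus\mathfrak M,
\]
and the seminorm $\|h\|_\mm=\|\wh h\|_{L^2(\mm)}$. Since
$|\mathfrak M|\lesssim R^{5\kappa-4}$, the part of $h$ with spectrum in
$\mathfrak M$ is pointwise $O(R^{-3/2}\|h\|_2)$. Hence
\begin{equation}\label{eq:remove}
 \|\one_{Y^c}h\|_\mm\le\|h\|_\mm+\|\one_Yh\|_2
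 \lesssim\|h\|_\mm+R^{-1/2}\|h\|_2
 \qquad\text{if }\#Y\lesssim R^2 .
\end{equation}

Given at most three vectors of $\Z^4$ of length at most $t$, where
$t\ge1$, there is $n\in\Z^4$ orthogonal to them with $0<|n|\le t^3$.
Indeed, complete a maximal independent subfamily to an independent triple
with coordinate vectors, and take the exterior product.

\subsection{The Kloosterman refinement and sampling}
Put $K_\lambda(\ell,q)=\sum_{a\in\Z_q^\times}e_q(-a\lambda)G(a,\ell,q)$.
The following formula is due to Magyar \cite[Lemma~1 and (1.13)]{Mag07};
see also \cite[Section~2]{Hug}.

\begin{proposition}\label{prop:magyar}
There is a smooth function $\Psi$, supported in $[-1/4,1/4]^4$ and equal
to one on $[-1/8,1/8]^4$, such that, uniformly in $\xi$,
\[
 \frac1\lambda\sum_{|n|^2=\lambda}e(-n\cdot\xi)
 =\pi^2\sum_{q\le\sqrt\lambda}\sum_{\ell\in\Z^4}K_\lambda(\ell,q)
 \Psi(q\xi-\ell)\wt{d\sigma_\lambda}(\xi-\ell/q)+O(\lambda^{-1/4+\eps}).
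\]
If $q=2^jq'$ with $q'$ odd, then
\begin{equation}\label{eq:weil}
 |K_\lambda(\ell,q)|\lesssim q^{-3/2+\eps}\,2^{j/2}\gcd(q',\lambda)^{1/2}.
\end{equation}
\end{proposition}

We also use the bounds of Weil and Sali\'e for an odd prime modulus
\cite[Chapters~11 and~12]{IK}:
\begin{equation}\label{eq:salie}
 \Big|\sum_{a\in\Z_p^\times}\Big(\frac ap\Big)^{\rho}
 e_p(ad+a^{-1}d')\Big|\le2\sqrt p
 \qquad\text{if $\rho$ is odd or $p\nmid d$}.
\end{equation}
The next statement is a special case of \cite[Corollary~2.1]{MSW}.

\begin{proposition}\label{prop:sampling}
Let $q\in\N$, and let $(m_j)$ be a countable family of bounded multipliers
supported in $(-1/(2q),1/(2q)]^4$. The $\ell^2(\Z^4)$ norm of the maximal
operator associated with the multipliers
$\sum_{\ell\in\Z^4}m_j(\xi-\ell/q)$ is at most an absolute constant times
the $L^2(\R^4)$ norm of the maximal operator associated with $(m_j)$.
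\end{proposition}

\subsection{Polynomials and integer points}
We need Heath-Brown's bound for curves in boxes with unequal sides. See
\cite[(3)]{BHB}, and \cite[Section~2]{Die} for this formulation.

\begin{proposition}\label{prop:curves}
Let $\Phi\in\Z[s,t]$ be irreducible over $\Q$, and let $X_1,X_2\ge2$. Let
$T$ be the maximum of $X_1^iX_2^j$ over the monomials $s^it^j$ occurring
in $\Phi$. The number of integer zeros of $\Phi$ with $|s|\le X_1$ and
$|t|\le X_2$ is
\[
 \lesssim_{\deg\Phi,\eps}(X_1X_2)^\eps
 \exp\Big(\frac{\log X_1\log X_2}{\log T}\Big).
\]
\end{proposition}

\begin{lemma}\label{lem:remez}
Let $1\le k\le4$ and $R^{-1/2}\lesssim\alpha\le1$. Suppose that a
polynomial of degree at most $8$ in $k$ variables is bounded by $1$ on
$\alpha R^k$ points of $\{0,\dots,R-1\}^k$. Then its coefficients of
degree $j$ are $O(\alpha^{-8k}R^{-j})$.
\end{lemma}
\begin{proof}
For $k=1$, use Lagrange interpolation at nine of the points with mutual
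distances $\gtrsim\alpha R$. For $k>1$, at least $\alpha R^{k-1}/2$ lines
parallel to the last axis contain $\alpha R/2$ of the points. Apply the
case $k=1$ on these lines, and then the case $k-1$ to the coefficient of
each power of the last variable.
\end{proof}

\section{A decomposition with factorable moduli}\label{sec:moduli}
Let
\[
 B=\{0,\dots,R-1\}^4,\qquad B'=[-3R,3R]^4\cap\Z^4\quad\text{and}\quad
 B''=[-6R,6R]^4\cap\Z^4 .
\]
Fix an even smooth function $w$ with
$\one_{[-2,2]^4}\le w\le\one_{[-3,3]^4}$. In this section, $\lambda$ is an
arbitrary integer-valued function on a subset of $B'$, and $g$ is
supported in that subset. We study the adjoint of the linearized maximal
operator,
\[
 Ug(y)=R^{-2}\sum_xg(x)\,w\Big(\frac{x-y}R\Big)
 \one_{\{|x-y|^2=\lambda(x)\}} .
\]
Let $V_\theta$ be convolution with $R^{-2}w(n/R)e(\theta|n|^2)$. For a
bounded function $\omega$ on $\T$, put
\[
 U[\omega]g=\int_\T\omega(\theta)V_\theta\big(e(-\theta\lambda)g\big)\,d\theta .
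\]
Then $U=U[1]$, and $U[\omega]g$ is supported in $B''$.

\subsection{Changing the weight on the circle}
\begin{lemma}\label{lem:weight}
For $1\le L\le R^{\kappa/3}$,
\[
 \|U[\omega]g\|_2\lesssim\|\omega\|_\infty\log R\,\|g\|_2
 \quad\text{and}\quad
 \|U[\omega]g\|_\mm\lesssim
 \big(L^4\|\omega\|_1+L^{-1/2}\|\omega\|_\infty\log R\big)\|g\|_2 .
\]
\end{lemma}
\begin{proof}
Let $v_\theta$ be the multiplier of $V_\theta$. By duality, it suffices to
estimate $\int|\omega(\theta)|\,\|v_\theta\wh f\|_2\,d\theta$ when
$\|f\|_2=1$. For the second bound, we may assume that $\wh f$ vanishes on
$\mathfrak M$.

For each $\theta$, choose a reduced fraction with $\theta=a/q+\beta$,
$q\le R$ and $|\beta|\le1/(qR)$. Put $u=q/R+qR|\beta|\in[1/R,2]$. Poisson
summation gives
\[
 v_\theta(\xi)=R^2\sum_{\ell\in\Z^4}G(a,\ell,q)
 \int w(z)e\big(\beta R^2|z|^2-R(\xi-\ell/q)\cdot z\big)\,dz .
\]
By stationary and nonstationary phase, the integral is
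$O\big((1+|\beta|R^2)^{-2}(1+|q\xi-\ell|/u)^{-6}\big)$. Hence
\begin{equation}\label{eq:theta}
 |v_\theta(\xi)|\lesssim u^{-2}\big(1+\dist{q\xi}/u\big)^{-1}.
\end{equation}
For dyadic $t\in[1/R,2]$, let $\Theta_t=\{\theta:t/2<u\le t\}$. On this
set $q\le tR$, and each $q$ accounts for measure at most $2t/R$. Thus, by
Cauchy--Schwarz,
\begin{equation}\label{eq:cusp}
 \int_{\Theta_t}\|v_\theta\wh f\|_2\,d\theta
 \lesssim\Big(\int_{\T^4}\frac1{tR}\sum_{q\le tR}
 \frac{|\wh f(\xi)|^2}{(1+\dist{q\xi}/t)^2}\,d\xi\Big)^{1/2}\le1 .
\end{equation}
Summing over $t$ proves the first bound.

For the second, the sets $\Theta_t$ with $t>L^{-2}$ contribute
$O(L^4\|\omega\|_1)$ by \eqref{eq:theta}. For $t\le L^{-2}$ and
$\xi\in\mm$, we claim that
\begin{equation}\label{eq:count}
 \#\{1\le q\le tR:\dist{q\xi}\le Lt\}\lesssim tR/L .
\end{equation}
This improves \eqref{eq:cusp} to $O(L^{-1/2})$ and completes the proof.

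If $\dist{k\xi}>2Lt$ for all $1\le k\le L$, then the integers counted in
\eqref{eq:count}, together with $0$, are $L$-separated, and the claim
follows. Otherwise there is $k\le L$ such that $\gamma=\dist{k\xi}$
satisfies $R^{\kappa-1}<\gamma\le2Lt$. As $q$ runs through a residue class
modulo $k$, one coordinate of $q\xi$ moves around $\T$ in steps of length
$\gamma$, through a total distance at most $\gamma tR/k$. The count is
therefore
\[
 \lesssim k\Big(1+\frac{\gamma tR}k\Big)\frac{Lt}\gamma
 \le L^2tR^{1-\kappa}+Lt^2R\lesssim\frac{tR}L .\qedhere
\]
\end{proof}

For an odd integer $q>12R$, define a function on $\Z_q^4$ by
\[
 T_qg(y)=\frac1{q^2\varphi(q)}\sum_xg(x)\,c_q\big(|x-y|^2-\lambda(x)\big).
\]
The box $B''$ embeds in $\Z_q^4$. Expanding $c_q$ writes $T_q$ as an
average of isometries, so $\|T_qg\|_2\le\|g\|_2$. For $|\beta|\le R^{-2}$
and $\eta\in\R^4$, put
\[
 g_{\beta,\eta}(x)=e\big(\eta\cdot x/R-\beta\lambda(x)\big)g(x)
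 \quad\text{and}\quad
 d\nu(\beta,\eta)=R^2(1+|\eta|)^{-6}\,d\beta\,d\eta .
\]

\begin{proposition}\label{prop:jutila}
Let $\mathcal Q\subset[RD,4RD]$ be a set of $\gtrsim RD/\log^2R$ odd
integers $q$ with $\varphi(q)\ge q/2$. Then $U=J+E$, where
\[
 \|Eg\|_2\lesssim\log^3R\,\|g\|_2,\qquad
 \|Eg\|_\mm\lesssim D^{-1/11}\|g\|_2,
\]
and
\begin{equation}\label{eq:J}
 |Jg(y)|\lesssim D^2\,\one_{B''}(y)
 \int\E_{q\in\mathcal Q}|T_qg_{\beta,\eta}(y)|\,d\nu(\beta,\eta).
\end{equation}
\end{proposition}
\begin{proof}
Put $\Sigma=\sum_{q\in\mathcal Q}\varphi(q)\gtrsim(RD/\log R)^2$. Following
Jutila \cite{Jut}, let
\[
 I(\theta)=\frac{R^2}{2\Sigma}\sum_{q\in\mathcal Q}\sum_{a\in\Z_q^\times}
 \one_{\{\dist{\theta-a/q}\le R^{-2}\}},
\]
and set $J=U[I]$ and $E=U[1-I]$. The fractions are
$(4RD)^{-2}$-separated, so $\|I\|_\infty\lesssim\log^2R$. The function $I$
has mean one. For $k\ne0$, its $k$-th Fourier coefficient is at most
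\[
 \frac{\min\{1,R^2/|k|\}}\Sigma\sum_{q\le4RD}\gcd(q,k)
 \lesssim\frac{|k|^\eps\log^2R}{RD}\min\{1,R^2/|k|\}.
\]
Hence $\|1-I\|_1\le\|1-I\|_2\lesssim R^\eps/D$. Lemma~\ref{lem:weight} with
$L=D^{1/5}$ gives the bounds for $E$.

Let $w_\beta(z)=w(z)e(\beta R^2|z|^2)$. Fourier inversion of
$w_\beta((x-y)/R)$ gives
\[
 Jg(y)=\frac1{2\Sigma}\int_{|\beta|\le R^{-2}}\int_{\R^4}
 \wt{w_\beta}(\eta)e(-\eta\cdot y/R)
 \sum_{q\in\mathcal Q}q^2\varphi(q)T_qg_{\beta,\eta}(y)\,d\eta\,d\beta .
\]
Since $|\wt{w_\beta}(\eta)|\lesssim(1+|\eta|)^{-6}$, this proves
\eqref{eq:J}.
\end{proof}

\subsection{Moduli with two prime factors}
Given $P$, we make the choice
\begin{equation}\label{eq:choice}
 D=P^{1/5},\qquad Z=RD/P,\qquad
 \mathcal Q=\{pr:\ p\in[P,2P],\ r\in[Z,2Z],\ p,r\text{ prime}\}.
\end{equation}
By Chebyshev's estimate, Proposition~\ref{prop:jutila} applies. We write
$\E_r$ for the average over the primes $r\in[Z,2Z]$. Since
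$D^2P^{-1/2}=P^{-1/10}$, Minkowski's inequality gives the following
criterion.

\begin{corollary}\label{cor:criterion}
Suppose that $\|g\|_2\le1$ and that, uniformly in $\beta$, $\eta$ and the
prime $p\in[P,2P]$,
\[
 \E_r\|T_{pr}g_{\beta,\eta}\|_2^2\lesssim(1+|\eta|)P^{-1}\log R .
\]
Then $\|Ug\|_\mm\lesssim P^{-1/55}$.
\end{corollary}

Fix $p\in[P,2P]$ and define vectors $\kk_x\in\ell^2(\Z_p^4)$ by
\[
 \kk_x(y)=\frac{c_p(|x-y|^2-\lambda(x))}{p^2(p-1)} .
\]
They satisfy $\|\kk_x\|_2\le1$ and depend only on $(x,\lambda(x))$ modulo
$p$. The large factor of the modulus produces the condition
\eqref{eq:collision}.

\begin{lemma}\label{lem:large}
For a prime $r\in[Z,2Z]$,
\[
 \|T_{pr}g\|_2^2\le2\sum_X\Big\|\sum_{x\in X}g(x)\kk_x\Big\|_2^2,
\]
where $X$ runs over the level sets of $x\mapsto(x,\lambda(x))\bmod r$.
\end{lemma}
\begin{proof}
Identify $\Z_{pr}^4$ with $\Z_p^4\times\Z_r^4$. Since $c_{pr}=c_pc_r$,
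\[
 T_{pr}g(\cdot,y)=\E_{a\in\Z_r^\times}\,r^{-2}
 \sum_xg(x)e_r\big(a(|x-y|^2-\lambda(x))\big)\kk_x,\qquad y\in\Z_r^4 .
\]
Cauchy--Schwarz in $a$ and orthogonality in $y$ give
\[
 \|T_{pr}g\|_2^2\le\frac1{r-1}\sum_{a\in\Z_r^\times}\sum_{z\in\Z_r^4}
 \Big\|\sum_{x\equiv z\,(r)}g(x)e_r(-a\lambda(x))\kk_x\Big\|_2^2 .
\]
Add the nonnegative term $a=0$ and use orthogonality in $a$.
\end{proof}

The small factor gives a saving for centers in a hyperplane, whatever
their radii.

\begin{lemma}\label{lem:small}
Let $n\in\Z^4$ with $0<|n|^2<P$, and let the points of $X$ be distinct
modulo $p$. Then
\[
 \Big\|\sum_{x\in X}g(x)\kk_x\Big\|_2^2\le\frac2{p-1}\sum_{x\in X}|g(x)|^2
 +\sum_{\substack{x,x'\in X\\ n\cdot x\ne n\cdot x'}}
 g(x)\overline{g(x')}\langle\kk_x,\kk_{x'}\rangle .
\]
\end{lemma}
\begin{proof}
After expanding the square, it suffices to treat the case in which
$n\cdot x$ is constant on $X$. By a translation we may assume that
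$X$ lies modulo $p$ in $n^\perp\subset\Z_p^4$. Since $p\nmid|n|^2$, each
$y\in\Z_p^4$ is uniquely $z+tn$ with $z\in n^\perp$ and $t\in\Z_p$, and the
scalar product is nondegenerate on $n^\perp$. We have
\[
 \sum_{x\in X}g(x)\kk_x(z+tn)
 =\frac1{p^2(p-1)}\sum_{a\in\Z_p^\times}e_p(a|n|^2t^2)h_a(z),
\]
where $h_a(z)=\sum_{x\in X}g(x)e_p(a(|x-z|^2-\lambda(x)))$. Plancherel's
theorem on $n^\perp$ gives $\|h_a\|_2^2=p^3\sum_X|g|^2$. The map
$t\mapsto|n|^2t^2$ is at most two-to-one, so the squared norm is at most
\[
 \frac{2p}{p^4(p-1)^2}\sum_{a\in\Z_p^\times}\|h_a\|_2^2
 =\frac2{p-1}\sum_{x\in X}|g(x)|^2 .\qedhere
\]
\end{proof}

Let $r\ge Z$ be an integer not divisible by $p$. Distinct points of $B'$
which are congruent modulo $r$ are distinct modulo $p$, since $pr>6R$.
Their difference is $rm$ with $|m|\le12P/D\le P$. Thus
Lemma~\ref{lem:small} applies to any subset of $B'$ contained in a
residue class modulo $r$, and only $O(P^4)$ vectors $m$ occur.

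\section{Quadratic choices of the radius}\label{sec:quadratic}
We call a nonzero polynomial $Q\in\Q[x_1,\dots,x_4]$ of degree at most two
an \emph{$H$-quadratic} if its coefficients of degree $j$ are at most
$HR^{2-j}$ in absolute value and $NQ$ has integer coefficients for some
integer $1\le N\le H$.

In this section, $Q$ is an $H$-quadratic and $\lambda$ is its restriction
to $\{x\in B':Q(x)\in\Z\}$. Put $Y_0=\{y_0\}$ if $Q(x)=|x-y_0|^2$
identically for some $y_0\in\Z^4$, and $Y_0=\varnothing$ otherwise.

\begin{proposition}\label{prop:quadratic}
Let $\delta_1=10^{-26}$ and $H\le R^{\delta_1}$. If $g$ is supported in
$\{x\in B:Q(x)\in\Z\}$, then
\[
 \|\one_{Y_0^c}Ug\|_\mm\lesssim R^{-\delta_1}\|g\|_2 .
\]
\end{proposition}

Let $\chi(x)=w(x/R)\one_{\{Q(x)\in\Z\}}$, and note that the second factor
is $N$-periodic. In the proposition $g=\chi g$, so we may decompose $g$ in
frequency and then multiply each piece by $\chi$.

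\subsection{Plane waves}
\begin{lemma}\label{lem:plane}
Let $g(x)=\chi(x)e(\xi\cdot x)$. Then, uniformly in $\xi\in\T^4$,
\[
 \|\one_{Y_0^c}Ug\|_\mm\lesssim R^{2-1/1100}.
\]
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:jutila} with $D=R^{1/100}$. Let $\mathcal Q$
consist of the primes in $[RD,2RD]$ which do not divide every coefficient
of $NQ$. At most two primes are excluded. Write
\[
 |x-y|^2-Q(x)=x\cdot\bC x+(b-2y)\cdot x+|y|^2+c,
\]
where $\bC$ is symmetric of rank $\rho$. The minors of the integer matrix
$2N\bC$ are $O(H^8)$. Hence $\bC$ has rank $\rho$ modulo each
$p\in\mathcal Q$. By Cramer's rule, there are $4-\rho$ integer vectors
$v_i$ of size $O(H^6)$ which form a basis of its kernel both over $\Q$ and
modulo each such $p$.

We first estimate the complete sums
\[
 S_u(y)=\frac1{p^2(p-1)}\sum_{a\in\Z_p^\times}\sum_{x\in\Z_p^4}
 e_p\big(a(|x-y|^2-Q(x))+u\cdot x\big),\qquad u,y\in\Z_p^4 .
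\]
The inner sum has modulus $p^{4-\rho/2}$ if $a(b-2y)+u$ is orthogonal to
every $v_i$, and vanishes otherwise. For each $a$, this condition holds
for $p^\rho$ values of $y$. Let $Y_p$ be the set of the $p^\rho$ points
$y\in\Z_p^4$ with $(b-2y)\cdot v_i=0$ for all $i$. For $y\notin Y_p$ at
most one $a$ contributes, and so
\begin{equation}\label{eq:off}
 \sum_{y\notin Y_p}|S_u(y)|^2
 \le(p-1)p^\rho\,\frac{p^{8-\rho}}{p^4(p-1)^2}\lesssim p^3 .
\end{equation}
For $y\in Y_p$, completing the square shows that $|S_u(y)|$ is zero or
equals $p^{2-\rho/2}/(p-1)$ times the left side of \eqref{eq:salie}, with
suitable $d=d(y)$ and $d'$. If $\rho=3$, this is $O(1)$. If $\rho=4$, it
is at most $1$, and it is $O(p^{-1/2})$ unless
\[
 d(y)=|y|^2+c-\tfrac14(b-2y)\cdot\bC^{-1}(b-2y)
\]
vanishes. This polynomial is identically zero only if $\bC$ is the
identity, $b=0$ and $c=0$ modulo $p$. That would mean $Q\equiv0\pmod p$,
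which we have excluded. Hence $d$ has $O(p^3)$ zeros. We conclude that
$\|S_u\|_2^2\lesssim p^3$ when $\rho\ge3$.

If $\rho\ge3$, redefine $Y_p=\varnothing$ and put $Y=\varnothing$. If
$\rho\le2$, put
\[
 Y=\{y\in B'':(b-2y)\cdot v_i=0\text{ for all }i\}.
\]
In all cases the left side of \eqref{eq:off} is $O(p^3)$, the set $Y$ lies
in a two-dimensional affine plane, and $Y_0\cap B''\subset Y$.

Next we estimate $Ug$ outside $Y$. The function $g_{\beta,\eta}$ is the
product of $\one_{\{Q\in\Z\}}$, a plane wave and $\psi(x/R)$, where
$\psi(z)=w(z)e(-\beta Q(Rz))$. The first factor is a combination of plane
waves whose coefficients have $\ell^1$ norm at most $N^2$. Also
$|\wt\psi(\zeta)|\lesssim(1+|\zeta|/H)^{-5}$. By Poisson summation,
$g_{\beta,\eta}$, viewed on $\Z_p^4$, equals $\sum_u\gamma_ue_p(u\cdot x)$
with
\[
 \sum_u|\gamma_u|\le N^2\sup_{\zeta\in\R^4}\Big(\frac Rp\Big)^4
 \sum_{u\in\Z^4}|\wt\psi(Ru/p-\zeta)|\lesssim H^6 .
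\]
Since $T_pg_{\beta,\eta}=\sum_u\gamma_uS_u$, its $\ell^2$ norm outside
$Y_p$ is $O(H^6p^{3/2})$.

For $\rho\le2$ and $y\in B''\setminus Y$, some $N(b-2y)\cdot v_i$ is a
nonzero integer smaller than $R^2$ in absolute value. So a point of
$B''\setminus Y$ reduces into $Y_p$ for at most one $p\in\mathcal Q$. The
functions $\one_{Y_p}|T_pg_{\beta,\eta}|$ therefore have disjoint supports
in $B''\setminus Y$, and their average has norm at most
$(\#\mathcal Q)^{-1/2}\|g\|_2\lesssim R^{3/2}$ there. Now \eqref{eq:J}
gives
\[
 \|\one_{Y^c}Jg\|_2\lesssim D^2H^6(RD)^{3/2}\le R^{8/5}.
\]
By \eqref{eq:remove} and the bounds for $E$, we also have
$\|\one_{Y^c}Eg\|_\mm\lesssim R^{2-1/1100}$.

It remains to consider $Y\setminus Y_0$. We have
$|Ug(y)|\le R^{-2}\mathcal N(y)$, where $\mathcal N(y)$ counts the
$x\in B'$ with $|x-y|^2=Q(x)$. For $y\notin Y_0$ this equation is
nontrivial, so $\mathcal N(y)\lesssim R^3$. For fixed $x$, its solutions
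$y\in Y$ lie on a circle of radius $\varrho\lesssim R$. By Jarn\'ik's
classical argument there are $O(R^{2/3})$ of them: three lattice points on
the circle span a triangle of area at least $1/2$, so an arc containing
them has length $\gtrsim\varrho^{1/3}$. Thus
$\sum_{y\in Y}\mathcal N(y)\lesssim R^{14/3}$, and
\[
 \|\one_{Y\setminus Y_0}Ug\|_2^2\lesssim R^{-4}R^3R^{14/3}=R^{11/3}.
\]
The three estimates together prove the lemma.
\end{proof}

\subsection{Frequencies with few linear relations}
For $\xi\in\T^4$, let $\mathcal V_P(\xi)\subset\R^4$ be the span of
\[
 \{m\in\Z^4:|m|\le P^{30},\ \dist{m\cdot\xi}\le P^{30}/R\}.
\]

\begin{lemma}\label{lem:nonresonant}
Let $H<P$ and let $n\in\Z^4$ with $0<|n|^2<P$. Suppose that
$g\in\ell^2(\Z^4)$ and that $\mathcal V_P(\xi)\subset n^\perp$ whenever
$\wh g(\xi)\ne0$. Then $\|U(\chi g)\|_\mm\lesssim P^{-1/55}\|g\|_2$.
\end{lemma}
\begin{proof}
Let $\|g\|_2=1$, use the moduli \eqref{eq:choice}, and put
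$h=(\chi g)_{\beta,\eta}$. Since $p>N$, we may define $\kk_x$ for all
$x\in\Z^4$ by reducing $Q$ modulo $p$. It is $p$-periodic in $x$. Put
\[
 \Gamma_m(r)=\sum_xh(x)\overline{h(x+rm)}\langle\kk_x,\kk_{x+rm}\rangle,
\]
so that $|\Gamma_m(r)|\le1$. For every integer $r\in[Z,2Z]$ with
$p\nmid r$, Lemma~\ref{lem:small} gives
\[
 \sum_{z\in\Z_r^4}\Big\|\sum_{x\equiv z\,(r)}h(x)\kk_x\Big\|_2^2
 \le\frac2{p-1}+\sum_{\substack{|m|\le P\\ n\cdot m\ne0}}\Gamma_m(r).
\]
If $r$ is prime, then $x\bmod r$ determines $\lambda(x)\bmod r$, because
$r>N$. In that case the left side is at least $\|T_{pr}h\|_2^2/2$, by
Lemma~\ref{lem:large}. It is nonnegative for the other $r$. Hence
\begin{equation}\label{eq:allr}
 \E_r\|T_{pr}h\|_2^2\lesssim\log R\,\bigg(\frac1P+
 \sum_{\substack{|m|\le P\\ n\cdot m\ne0}}
 \Big|\frac1Z\sum_{\substack{Z\le r\le2Z\\ p\nmid r}}\Gamma_m(r)\Big|\bigg),
\end{equation}
where the inner sum runs over integers.

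Fix $m$, and put $m'=pNm$ and $t_0=\lfloor RP^{-15}\rfloor$. Replace $r$
by $r+tpN$ and average over $1\le t\le t_0$. This changes the normalized
inner sum by $O(t_0pN/Z)=O(P^{-12})$. By the periodicity of $\kk_x$,
\[
 |\E_t\Gamma_m(r+tpN)|\le\|\E_th(\cdot+tm')\|_2 .
\]
The function $h$ is the product of $g$, the $m'$-periodic function
$\one_{\{Q\in\Z\}}$, and a bounded function with Lipschitz constant
$O((P+|\eta|)/R)$. Since $|tm'|\le2RP^{-12}$,
\[
 \|\E_th(\cdot+tm')\|_2\lesssim\|\E_tg(\cdot+tm')\|_2+(1+|\eta|)P^{-11}.
\]
We have $|m'|\le P^{30}$ and $n\cdot m'\ne0$. Thus
$\dist{m'\cdot\xi}>P^{30}/R$ whenever $\wh g(\xi)\ne0$, and summing a
geometric series gives $\|\E_tg(\cdot+tm')\|_2\lesssim P^{-15}$. The sum
over $m$ in \eqref{eq:allr} is therefore $O((1+|\eta|)P^{-7})$, and
Corollary~\ref{cor:criterion} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:quadratic}}
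\begin{proof}
Let $\|g\|_2=1$. Put $P_0=R^{\delta_1}$ and $P_j=P_{j-1}^{10^5}$ for
$1\le j\le4$, so that $P_4=R^{10^{-6}}$. Let
$\Omega=\{\xi:\mathcal V_{P_4}(\xi)=\R^4\}$, and write $g=g_1+g_2$ with
$\wh{g_2}=\one_\Omega\wh g$.

If $\xi\notin\Omega$, the five spaces $\mathcal V_{P_j}(\xi)$ are nested and
have dimension at most three. So
$\mathcal V_{P_j}(\xi)=\mathcal V_{P_{j-1}}(\xi)$ for some $1\le j\le4$, and
this space is orthogonal to some $n\in\Z^4$ with $0<|n|\le P_{j-1}^{90}$.
Partition $\Omega^c$ according to the pair $(j,n)$ and apply
Lemma~\ref{lem:nonresonant} with $P=P_j$ to each piece of $g_1$. We obtain
\[
 \|U(\chi g_1)\|_\mm\lesssim\sum_{j=1}^4P_{j-1}^{360}P_j^{-1/55}
 \lesssim P_0^{-1}.
\]
By \eqref{eq:remove} and Lemma~\ref{lem:weight}, the same bound holds for
$\one_{Y_0^c}U(\chi g_1)$.

For independent $m_1,\dots,m_4\in\Z^4$, the map
$\xi\mapsto(m_i\cdot\xi)_i$ preserves Haar measure on $\T^4$. Hence
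$|\Omega|\lesssim P_4^{480}(P_4^{30}/R)^4$, and
$\|\wh{g_2}\|_1\lesssim P_4^{300}R^{-2}$. Fourier inversion and
Lemma~\ref{lem:plane} give
\[
 \|\one_{Y_0^c}U(\chi g_2)\|_\mm\lesssim P_4^{300}R^{-1/1100}\le P_0^{-1}.
\]
Since $Ug=U(\chi g_1)+U(\chi g_2)$, the proof is complete.
\end{proof}

\section{An inverse theorem for the choice of the radius}\label{sec:inverse}
In this section, $\lambda:B\to[R^2,4R^2)\cap\Z$ is arbitrary. Our aim is
the following estimate.

\begin{theorem}\label{thm:minor}
There is an absolute constant $\delta_2\in(0,\kappa]$ with the following
property. For every such $\lambda$, there are a set $B^\circ\subset B$ and
points $y(x)\in\Z^4$, $x\in B^\circ$, with $|x-y(x)|^2=\lambda(x)$, such
that, for all $g$ supported in $B$,
\[
 \Big\|Ug-R^{-2}\sum_{x\in B^\circ}g(x)\one_{\{y(x)\}}\Big\|_\mm
 \lesssim R^{-\delta_2}\|g\|_2 .
\]
\end{theorem}

\subsection{Congruences along a line}
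\begin{lemma}\label{lem:line}
Let $S\subset\{0,\dots,R-1\}$, $\mu:S\to[0,4R^2]\cap\Z$ and
$R^{-1/2000}\le\alpha\le1$. Suppose that there are at least $\alpha R^2$
pairs $(s,s')\in S^2$ such that $s'-s$ is a prime which is at least
$R^{1/2}$ and divides $\mu(s')-\mu(s)$. Then $\mu$ agrees with a
polynomial of degree at most two on $\gtrsim\alpha^{339}R$ points of $S$.
\end{lemma}
\begin{proof}
Call $s'$ a neighbor of $s$ if $(s,s')$ is such a pair. At least
$\alpha R/2$ points have at least $\alpha R/2$ neighbors. By averaging,
there are distinct $s_1,\dots,s_{338}\in S$ and a set $S'\subset S$ with
$\#S'\gtrsim\alpha^{339}R$ such that each $s_i$ is a neighbor of each
$s\in S'$.

A polynomial $\Phi(s,t)$ of degree at most $25$ in each variable has
$676=2\cdot338$ coefficients, and its monomials are $O(R^{75})$ on the
graph of $\mu$. By Siegel's lemma, there is such a polynomial $\Phi\ne0$,
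with integer coefficients of size $O(R^{75})$, which vanishes at all the
points $(s_i,\mu(s_i))$. For $s\in S'$, the integer $\Phi(s,\mu(s))$ is
$O(R^{150})$. It is divisible by each of the distinct primes $s_i-s$,
whose product is at least $R^{169}$. Hence it is zero.

Some irreducible factor $\Phi_1$ of $\Phi$ therefore vanishes at
$\gtrsim\alpha^{339}R\ge R^{3/4}$ points of the graph of $\mu$. If $\Phi_1$
contained a monomial $s^it^j$ with $i+2j\ge3$, then
Proposition~\ref{prop:curves}, with $X_1=2R$ and $X_2=4R^2$, would allow
only $O(R^{2/3+\eps})$ such points. Thus $\Phi_1$ is a combination of
$1,s,s^2$ and $t$. The coefficient of $t$ is nonzero, since more than two
values of $s$ occur.
\end{proof}

\subsection{From four directions to one polynomial}
Let $m\in\Z^4\setminus\{0\}$. An \emph{$M$-parabola in direction $m$} is a
subset of $B\cap(x+\Z m)$, for some $x$, which has at least $R/M$ points
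and on which $\lambda(x+sm)$ is a polynomial in $s$ of degree at most two.

We say that $F_4$ is \emph{$M$-ruled in $F\subset B$} if there are linearly
independent $m_1,\dots,m_4\in\Z^4$ of length at most $M$ and sets
\[
 F_4\subset F_3\subset F_2\subset F_1\subset F
\]
such that each $F_j$ is a union of $M$-parabolas in direction $m_j$.
Starting from a point of $F_4$ and moving along parabolas in the
directions $m_4,m_3,m_2,m_1$, we see that
\begin{equation}\label{eq:ruled}
 F_4\ne\varnothing\quad\Longrightarrow\quad\#F\ge(R/M)^4 .
\end{equation}

\begin{lemma}\label{lem:concat}
Let $C_0=10^4$ and $M^{C_0}\le R^\kappa$. If $F_4$ is $M$-ruled in $B$ and
$\#F_4\ge R^4M^{-5}$, then $\lambda$ agrees with an $M^{C_0}$-quadratic on
at least $R^4M^{-C_0}$ points of $F_4$.
\end{lemma}
\begin{proof}
The lattice spanned by $m_1,\dots,m_4$ has index at most $M^4$. Choose
$x_0\in B$ whose coset contains at least $R^4M^{-9}$ points of $F_4$, and
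identify $x=x_0+\sum_js_jm_j$ with $s\in\Z^4$. By Cramer's rule,
$|s_j|\le2M^3R$ on $B$.

Call a triple of integers $\sigma_1<\sigma_2<\sigma_3$ in
$[-2M^3R,2M^3R]$ \emph{short} if $\sigma_3-\sigma_1\le8M$. There are
$O(M^5R)$ short triples. On an $M$-parabola in direction $m_j$, the
coordinate $s_j$ takes at least $R/M$ values in an interval of length $R$.
The diameters of the triples of consecutive values have sum at most $2R$,
so at least $R/(2M)$ of these triples are short. A uniformly random short
triple therefore consists of such values with probability
$\gtrsim M^{-6}$.

For each of the $40$ words $v\in\{1,2,3\}^k$, $0\le k\le3$, choose
independently a random short triple
$(\sigma_{v1},\sigma_{v2},\sigma_{v3})$. Given $s\in F_4$, put
$s^\varnothing=s$. For $v$ of length $k$, let $s^{vi}$ be obtained from
$s^v$ by replacing its $(4-k)$-th coordinate with $\sigma_{vi}$. Call $s$
\emph{good} if, for every $v$ of length $k\le3$, the points
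$s^v,s^{v1},s^{v2},s^{v3}$ lie on one of the parabolas forming $F_{4-k}$.
Since the sets $F_j$ are nested, revealing the triples in order of length
shows that $s$ is good with probability $\gtrsim M^{-240}$. Fix a choice
with $\gtrsim R^4M^{-249}$ good points.

Let $L_{v1},L_{v2},L_{v3}$ be the Lagrange polynomials of the triple
attached to $v$. For good $s$, repeated interpolation gives
\[
 \lambda(s)=\sum_{i,j,k,l=1}^3\lambda(s^{ijkl})\,
 L_i(s_4)L_{ij}(s_3)L_{ijk}(s_2)L_{ijkl}(s_1).
\]
The points $s^{ijkl}$ do not depend on $s$. The right side is thus a fixed
polynomial of degree at most $8$. The product of the $40$ Vandermonde
determinants, which is at most $(8M)^{120}$, clears its denominators. In
the variable $x$ it becomes a polynomial $Q$ with a common denominator
$N\lesssim M^{120}(M^4)^8=M^{152}$.

At the good points, $0<Q<4R^2$. By Lemma~\ref{lem:remez}, the coefficients
of $Q$ of degree $j$ are $O(M^{7968}R^{2-j})$. For $j\ge3$ this is less
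than $1/N$, so these coefficients vanish. Hence $Q$ is an
$M^{C_0}$-quadratic.
\end{proof}

\subsection{Removing the ruled part}
\begin{lemma}\label{lem:decomp}
There is $\delta>0$, depending only on the exponent of $M$, with the
following property. Every $F\subset B$ has a subset $F^\sharp$, which is a
union of at most $M$ sets that are $M$-ruled in $F$, such that
\[
 \|Ug\|_\mm\lesssim R^{-\delta}\|g\|_2
 \qquad\text{for all $g$ supported in }F\setminus F^\sharp .
\]
\end{lemma}
\begin{proof}
Let $P\le M^{1/5000}$ and $0<|n|^2<P$. Call $m\in\Z^4$
\emph{transverse} if $|m|\le P$ and $n\cdot m\ne0$. We first show that if
$F'\subset B$ contains no $M$-parabola in a transverse direction, then
\begin{equation}\label{eq:uniform}
 \|Ug\|_\mm\lesssim P^{-1/55}\|g\|_2
 \qquad\text{for all $g$ supported in }F'.
\end{equation}
Let $\|g\|_2=1$. Lemmas~\ref{lem:large} and~\ref{lem:small} give
\[
 \E_r\|T_{pr}g_{\beta,\eta}\|_2^2\lesssim\frac1P+\frac{\log R}Z
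 \sum_{m\text{ transverse}}\ \sum_{(x,r)}|g(x)g(x+rm)| .
\]
The inner sum is over the primes $r\in[Z,2Z]$ and the points $x$ with
$x,x+rm\in F'$ and $r\mid\lambda(x+rm)-\lambda(x)$. Each progression
$x+\Z m$ contains fewer than $P^{-12}R^2$ such pairs. Otherwise
Lemma~\ref{lem:line} would produce an $M$-parabola in $F'$, since
$12\cdot339<5000$. By Cauchy--Schwarz on each progression, the inner sum
is at most $P^{-6}R$. Since $Z\ge R/P$, the right side is
$O(P^{-1}\log R)$, and Corollary~\ref{cor:criterion} proves
\eqref{eq:uniform}.

Now let $P_4=M^{1/5000}$ and $P_{j-1}=P_j^{1/1000}$ for $j=4,3,2$. Put
$P_0=1$ and $F(\varnothing)=F$. Suppose that $1\le j\le4$ and that
$F(\mathbf m)$ has been defined for an independent tuple
$\mathbf m=(m_1,\dots,m_{j-1})$ of vectors of length at most $P_{j-1}$.
Choose $n\in\Z^4$ orthogonal to these vectors with $0<|n|\le P_{j-1}^3$,
and take $P=P_j$. Remove $M$-parabolas in transverse directions from
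$F(\mathbf m)$, one at a time, until none is left. Let $F(\mathbf m,m)$ be
the union of those removed in direction $m$. The tuple $(\mathbf m,m)$ is
independent, and \eqref{eq:uniform} holds on what remains of
$F(\mathbf m)$.

After four stages we have $O(P_4^{16})$ sets $F(m_1,\dots,m_4)$, hence at
most $M$. Each is $M$-ruled in $F$. Let $F^\sharp$ be their union. The
set $F\setminus F^\sharp$ is the disjoint union of the remainders, of which
$O(P_{j-1}^{12})$ arise at stage $j$. The required norm is therefore
\[
 \lesssim\sum_{j=1}^4P_{j-1}^{12}P_j^{-1/55}\lesssim P_1^{-1/55}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:minor}}
\begin{proof}
Let $H=R^{\delta_1/2}$ and $M=H^{1/C_0}$. Remove from $B$, for as long as
possible, sets of at least $R^4/H$ points on which $\lambda$ agrees with an
$H$-quadratic. At most $H$ sets are removed. Let $B^\circ$ be the union of
those whose polynomial has the form $|x-y_0|^2$ with $y_0\in\Z^4$, and put
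$y(x)=y_0$ on such a set. For $g$ supported there,
$Ug(y_0)=R^{-2}\sum_xg(x)$, because $|x-y_0|<2R$. By
Proposition~\ref{prop:quadratic}, all the removed sets together contribute
$O(HR^{-\delta_1}\|g\|_2)=O(R^{-\delta_1/2}\|g\|_2)$ to the asserted
estimate.

Let $F$ be the remaining set. Lemma~\ref{lem:decomp} gives a power saving
on $F\setminus F^\sharp$. By Lemma~\ref{lem:concat} and the definition of
$F$, each set which is $M$-ruled in $F$ has fewer than $R^4M^{-5}$ points.
Hence $\#F^\sharp<(R/M)^4$. By \eqref{eq:ruled}, no nonempty set is
$M$-ruled in $F^\sharp$. A second application of Lemma~\ref{lem:decomp},
now to $F^\sharp$, gives a power saving on all of $F^\sharp$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
Fix a smooth $\phi$ with $\one_{[-1,1]^4}\le\phi\le\one_{[-2,2]^4}$, and put
$\phi_R(\xi)=\phi(R^{1-\kappa}\xi)$. Let $\Pi_R$ have the multiplier
\[
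 \sum_{q\le R^\kappa}\ \sideset{}{^*}\sum_{b}\phi_R(\xi-b/q),
\]
where the starred sum runs over $b\in\Z^4$ with $\gcd(b_1,\dots,b_4,q)=1$.
The terms have disjoint supports. The multiplier takes values in $[0,1]$,
equals one on $\mathfrak M$, and is supported in a set of measure
$O(R^{9\kappa-4})$. For every $k$, the kernel of $\Pi_R$ is
\begin{equation}\label{eq:Pi}
 O_k\big(R^{9\kappa-4}(1+R^{\kappa-1}|x|)^{-k}\big).
\end{equation}
Write $\Lambda(R)=\Lambda_0\cap[R^2,4R^2)$.

\subsection{The minor arcs}
\begin{proposition}\label{prop:minor}
For every $f\in\ell^2(\Z^4)$,
\[
 \Big\|\sup_{\lambda\in\Lambda(R)}
 \big(|A_\lambda(f-\Pi_Rf)|-O_\lambda f\big)_+\Big\|_2
 \lesssim R^{-\delta_2}\|f\|_2 .
\]
\end{proposition}
\begin{proof}
Let $\lambda(x)$ attain the supremum at $x$. Tile $\Z^4$ by translates
$B_i$ of $B$ and apply Theorem~\ref{thm:minor} on each of them. Let
$Th(x)$ be $R^{-2}$ times the sum of $h(y)$ over $|x-y|^2=\lambda(x)$, with
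the point $y(x)$ omitted whenever it is defined. The adjoint of
$\one_{B_i}T$ is the operator in Theorem~\ref{thm:minor}. Hence
$\one_{B_i}T(1-\Pi_R)$ has norm $O(R^{-\delta_2})$ on $\ell^2$.

By \eqref{eq:Pi}, the kernel of $T(1-\Pi_R)$ is $O(R^{-1}|x-y|^{-5})$ for
$|x-y|>4R$. For each $i$, split $f$ into its parts inside and outside the
$4R$-neighborhood of $B_i$. These neighborhoods have bounded overlap, so
$\|T(1-\Pi_R)f\|_2\lesssim R^{-\delta_2}\|f\|_2$.

Since $s_{\lambda(x)}\ge R^2$,
\[
 |A_{\lambda(x)}(f-\Pi_Rf)(x)|\le O_{\lambda(x)}f(x)+|T(1-\Pi_R)f(x)|
 +R^{-2}\max_{|n|\le2R}|\Pi_Rf(x-n)| .
\]
By \eqref{eq:Pi}, the last term is dominated by the convolution of $|f|$
with a kernel of $\ell^1$ norm $O(R^{9\kappa-2})$.
\end{proof}

\subsection{The major arcs}
Let $a_\lambda$ be the multiplier of $A_\lambda$. For a reduced fraction
$b/q$, define
\[
 \mathfrak a_\lambda(b/q)=\frac{\pi^2\lambda}{s_\lambda}
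 \sum_{k\in q\N}K_\lambda(kb/q,k).
\]
For $\lambda\in\Lambda(R)$ and $q\le R^\kappa$, let $W_{\lambda,q}$ have the
multiplier
\[
 \sideset{}{^*}\sum_b\mathfrak a_\lambda(b/q)\,
 \phi_R(\xi-b/q)\,\wt{d\sigma_\lambda}(\xi-b/q).
\]
We set $W_{\lambda,q}=0$ for $q>R^\kappa$. As always, only large $R$ are
considered.

\begin{lemma}\label{lem:major-error}
For every $f\in\ell^2(\Z^4)$,
\[
 \Big\|\sup_{\lambda\in\Lambda(R)}
 \Big|A_\lambda\Pi_Rf-\sum_qW_{\lambda,q}f\Big|\,\Big\|_2
 \lesssim R^{-1/50}\|f\|_2 .
\]
\end{lemma}
\begin{proof}
Write $k=2^jtu$ with $t\mid\lambda$. By \eqref{eq:weil} and the divisor
bound,
\[
 \sum_{k>R^{1/4}}\max_\ell|K_\lambda(\ell,k)|
 \lesssim\sum_{j\ge0}\sum_{t\mid\lambda}(2^jt)^{-1+\eps}
 \sum_{u>R^{1/4}/(2^jt)}u^{-3/2+\eps}\lesssim R^{-1/9}.
\]
Let $q\le R^\kappa$ and $\xi=b/q+\zeta$ with $\phi_R(\zeta)\ne0$. Consider
the terms of Proposition~\ref{prop:magyar} with denominator
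$k\le R^{1/4}$. For each $k$, at most one $\ell$ contributes. If
$\ell/k\ne b/q$, then $|\xi-\ell/k|\ge1/(2kq)$, and the Fourier decay of
the sphere gives
$|\wt{d\sigma_\lambda}(\xi-\ell/k)|\lesssim(kq/R)^{3/2}\le R^{-1}$. If
$\ell/k=b/q$, then $q\mid k$ and $\Psi(k\xi-\ell)=1$. It follows that
\[
 a_\lambda(b/q+\zeta)
 =\mathfrak a_\lambda(b/q)\wt{d\sigma_\lambda}(\zeta)+O(R^{-1/9}).
\]
In particular $\mathfrak a_\lambda(b/q)=O(1)$.

The kernel of $A_\lambda\Pi_R-\sum_qW_{\lambda,q}$ is therefore
$O(R^{9\kappa-4-1/9})$ everywhere. For $|x|>4R$ it is $O(R^{-1}|x|^{-5})$,
by the rapid decay of $\wt\phi$. These bounds do not depend on $\lambda$,
and they define a majorant of $\ell^1$ norm $O(R^{-1/50})$.
\end{proof}

The Gauss bound alone is not summable in $q$. We gain the missing power
from the fact that different denominators see disjoint parts of $\wh f$.

\begin{lemma}\label{lem:major}
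For every $j\ge0$ and $f\in\ell^2(\Z^4)$,
\[
 \sum_{2^j\le q<2^{j+1}}\Big\|\sup_\lambda|W_{\lambda,q}f|\Big\|_2
 \lesssim2^{-j/2}\|f\|_2 .
\]
\end{lemma}
\begin{proof}
Let $\mathcal D_q$ be the set of multiples of $q$ with the same prime
factors as $q$. For $q\mid k$,
\[
 K_\lambda(kb/q,k)=k^{-4}\sum_{n\in\Z_k^4}c_k(|n|^2-\lambda)e_q(n\cdot b).
\]
The Chinese remainder theorem therefore gives
\[
 \mathfrak a_\lambda(b/q)=\vartheta_q(\lambda)\sum_{k\in\mathcal D_q}
 \sum_{a\in\Z_k^\times}e_k(-a\lambda)G(a,kb/q,k),\qquad
 \vartheta_q(\lambda)=\frac{\pi^2\lambda}{s_\lambda}
 \prod_{p\nmid q}\sum_{i\ge0}K_\lambda(0,p^i).
\]
The factor at $p=2$ is $O(1)$ by the Gauss bound. For odd $p$ we have
$K_\lambda(0,p^i)=p^{-2i}c_{p^i}(\lambda)$, and the factor equals
$(1-p^{-2})\sum_{p^i\mid\lambda}p^{-i}$. By \eqref{eq:jacobi}, it follows
that $|\vartheta_q(\lambda)|\lesssim1$, uniformly in $q$ and
$\lambda\in\Lambda_0$.

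Let $\Omega_q$ be the union of the cubes $\dist{\xi-b/q}\le1/(10q^2)$ over
the reduced fractions $b/q$. It contains the support of the multiplier of
$W_{\lambda,q}$. Define $f_{k,a}$ by $\wh{f_{k,a}}=G(a,kb/q,k)\wh f$ on the
cube around $b/q$, and $\wh{f_{k,a}}=0$ outside $\Omega_q$. Then
\[
 |W_{\lambda,q}f|\lesssim\sum_{k\in\mathcal D_q}\sum_{a\in\Z_k^\times}
 |S_{\lambda,q}f_{k,a}|,
\]
where $S_{\lambda,q}$ has the multiplier
$\sum_{\ell\in\Z^4}(\phi_R\wt{d\sigma_\lambda})(\xi-\ell/q)$ for
$\lambda\in\Lambda(R)$ and $R^\kappa\ge q$. On $\R^4$, the maximal operator
of the multipliers $\phi_R\wt{d\sigma_\lambda}$ is dominated by the
composition of the Hardy--Littlewood and spherical maximal operators. It
is bounded on $L^2$ by Stein's theorem \cite{Ste}.
Proposition~\ref{prop:sampling} now gives
\[
 \Big\|\sup_\lambda|W_{\lambda,q}f|\Big\|_2
 \lesssim\sum_{k\in\mathcal D_q}\frac{\varphi(k)}{k^2}\,
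 \|\wh f\|_{L^2(\Omega_q)}=\frac1q\|\wh f\|_{L^2(\Omega_q)} .
\]
The sets $\Omega_q$, $2^j\le q<2^{j+1}$, are pairwise disjoint.
Cauchy--Schwarz in $q$ completes the proof.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem~\ref{thm:onepoint}]
Let $R_0$ be a large power of two. Summing Proposition~\ref{prop:minor} and
Lemma~\ref{lem:major-error} over the powers of two $R\ge R_0$, we obtain
\begin{equation}\label{eq:tail}
 \Big\|\sup_{\substack{\lambda\in\Lambda_0\\ \lambda\ge R_0^2}}
 \big(|A_\lambda f|-O_\lambda f\big)_+\Big\|_2
 \lesssim R_0^{-\delta_2}\|f\|_2
 +\sum_{q\ge1}\Big\|\sup_{\lambda\ge R_0^2}|W_{\lambda,q}f|\Big\|_2 .
\end{equation}
The sum is $O(\|f\|_2)$ by Lemma~\ref{lem:major}. Fix $R_0$. Each of the
finitely many remaining averages is a contraction on $\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
If $O_\lambda f(x)>\alpha/2$ for some $\lambda\in\Lambda_0$, then
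\eqref{eq:jacobi} gives a point $y$ with $0<|x-y|^2<|f(y)|/\alpha$. For
each $y$, there are $O(\alpha^{-2}|f(y)|^2)$ such $x$. At every other point
where $A_\star f>\alpha$, the supremum in Theorem~\ref{thm:onepoint}
exceeds $\alpha/2$. Chebyshev's inequality proves the weak type estimate.
Marcinkiewicz interpolation with $\ell^\infty$ gives strong type for $p>2$.
For $p\le2$,
\[
 \|A_\star\one_{\{0\}}\|_p^p=\sum_{\lambda\in\Lambda_0}s_\lambda^{1-p}
 \ge\sum_{\lambda\text{ prime}}\frac1{8(\lambda+1)}=\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
The lower bound follows by testing $\one_{\{0\}}$. For the upper bound,
combine Theorem~\ref{thm:onepoint} with
\[
 \Big\|\sup_{\lambda\in\Lambda}O_\lambda f\Big\|_2^2
 \le\sum_{\lambda\in\Lambda}s_\lambda^{-2}\sum_{|n|^2=\lambda}\|f\|_2^2
 =\|f\|_2^2\sum_{\lambda\in\Lambda}s_\lambda^{-1}.\qedhere
\]
\end{proof}

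\begin{proof}[Proof of Corollary~\ref{cor:ergodic}]
We use the same symbols for the operators induced on $X$, and put
$\mathcal Lh=\limsup_{\lambda\in\Lambda_0}|A_\lambda h|$. For
$h\in L^2(\mu)$ and $\alpha>0$,
\[
 \sum_{n\ne0}\mu\{|h\circ\tau^n|>\alpha|n|^2\}
 \lesssim\alpha^{-2}\|h\|_2^2 .
\]
By the Borel--Cantelli lemma, $O_\lambda h\to0$ almost everywhere.
Calder\'on's transference argument \cite{Cal} applies to the expression in
Theorem~\ref{thm:onepoint}, since for finitely many radii it is local and
commutes with translations. Hence $\|\mathcal Lh\|_2\lesssim\|h\|_2$.

We may assume that $\int f\,d\mu=0$. Fix $q_0\in\N$. For large $R_0$, let
$\Xi$ be the operator with multiplier
\[
 1-\sum_{q\le q_0}\ \sideset{}{^*}\sum_b\phi_{R_0}\big((\xi-b/q)/2\big).
\]
It is a contraction on $\ell^2$, its kernel is summable, and
$W_{\lambda,q}\Xi=0$ for $q\le q_0$ and $\lambda\ge R_0^2$. Compose
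\eqref{eq:tail} with $\Xi$, use Lemma~\ref{lem:major}, and transfer the
result to $X$. To do so, fix finitely many radii and approximate the
kernel of $\Xi$ in $\ell^1$ by finitely supported kernels. We obtain
\[
 \|\mathcal Lf\|_2\le\|\mathcal L(\Xi f)\|_2+\|\mathcal L(f-\Xi f)\|_2
 \lesssim\big(R_0^{-\delta_2}+q_0^{-1/2}\big)\|f\|_2+\|f-\Xi f\|_2 .
\]
By the ergodicity assumption, the spectral measure of $f$ has no atom at a
rational point. Hence $\|f-\Xi f\|_2\to0$ as $R_0\to\infty$. Letting
$R_0\to\infty$ and then $q_0\to\infty$ gives $\mathcal Lf=0$ almost
everywhere.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} T.~C. Anderson and J.~Madrid,
\emph{New bounds for discrete lacunary spherical averages},
arXiv:2001.11557.

\bibitem{BHB} T.~D. Browning and D.~R. Heath-Brown,
\emph{Plane curves in boxes and equal sums of two powers},
Math. Z. \textbf{251} (2005), 233--247.

\bibitem{Cal} A.~P. Calder\'on,
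\emph{Ergodic theory and translation-invariant operators},
Proc. Nat. Acad. Sci. U.S.A. \textbf{59} (1968), 349--353.

\bibitem{Die} R.~Dietmann,
\emph{On the distribution of Galois groups},
Mathematika \textbf{58} (2012), 35--44.

\bibitem{Gre} B.~Green,
\emph{Quadratic forms in 8 prime variables}, arXiv:2108.10401.

\bibitem{HY} R.~Han and F.~Yang,
\emph{Sharp $\ell^p$-improving estimates for fixed-radius discrete
spherical averages}, arXiv:2608.08893.

\bibitem{HNW} M.~Hormozi, J.~Niksi\'nski and B.~Wr\'obel,
\emph{Dimension-free estimates for full discrete maximal functions
associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{HugT} K.~Hughes,
\emph{Arithmetic analogues in harmonic analysis: results related to
Waring's problem}, Ph.D. thesis, Princeton University, 2012.

\bibitem{Hug} K.~Hughes,
\emph{The discrete spherical averages over a family of sparse sequences},
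J. Anal. Math. \textbf{138} (2019), 1--21.

\bibitem{Ion} A.~D. Ionescu,
\emph{An endpoint estimate for the discrete spherical maximal function},
Proc. Amer. Math. Soc. \textbf{132} (2004), 1411--1417.

\bibitem{IK} H.~Iwaniec and E.~Kowalski,
\emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol.~53,
2004.

\bibitem{Jut} M.~Jutila,
\emph{A variant of the circle method}, in: Sieve methods, exponential sums,
and their applications in number theory, Cambridge Univ. Press, 1997,
245--254.

\bibitem{KLM} R.~Kesler, M.~T. Lacey and D.~Mena Arias,
\emph{Lacunary discrete spherical maximal functions},
New York J. Math. \textbf{25} (2019), 541--557.

\bibitem{LLLS} S.~Lee, J.~Li, C.-W. Liang and C.-Y. Shen,
\emph{On endpoint estimates for discrete spherical averages over sparse
sequences}, arXiv:2608.03004.

\bibitem{Mag97} A.~Magyar,
\emph{$L^p$-bounds for spherical maximal operators on $\Z^n$},
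Rev. Mat. Iberoamericana \textbf{13} (1997), 307--317.

\bibitem{Mag02} A.~Magyar,
\emph{Diophantine equations and ergodic theorems},
Amer. J. Math. \textbf{124} (2002), 921--953.

\bibitem{Mag07} A.~Magyar,
\emph{On the distribution of lattice points on spheres and level surfaces
of polynomials}, J. Number Theory \textbf{122} (2007), 69--83.

\bibitem{MSW} A.~Magyar, E.~M. Stein and S.~Wainger,
\emph{Discrete analogues in harmonic analysis: spherical averages},
Ann. of Math. (2) \textbf{155} (2002), 189--208.

\bibitem{Mun} R.~Munshi,
\emph{Shifted convolution sums for $GL(3)\times GL(2)$},
Duke Math. J. \textbf{162} (2013), 2345--2362.

\bibitem{Ste} E.~M. Stein,
\emph{Maximal functions. I. Spherical means},
Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\bibitem{Wal} M.~N. Walsh,
\emph{The inverse sieve problem in high dimensions},
Duke Math. J. \textbf{161} (2012), 2001--2022.
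\end{thebibliography}
\end{document}
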